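# Eigenvectors under random perturbation: the exact threshold for every matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be any Hermitian matrix and $W$ a subgaussian Wigner matrix with unit-variance entries. We prove that the squared overlap between the $k$-th eigenvectors of $A$ and $A+W$ is $\big(1-\sum_{j\ne k}(\lambda_k-\lambda_j)^{-2}\big)_+$, up to an error that depends only on the eigengap and not on the dimension. The Rayleigh–Schrödinger estimates remain valid up to this threshold. For the top eigenvector, Zhong's bound holds with no assumption on $A$ at all. The proofs are self-contained and rest on a dimension-free local law.

## 1. Results

Let $A$ be a deterministic $n\times n$ Hermitian matrix, $n\ge2$, with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$ and orthonormal eigenvectors $u_j$.

Let $W$ be a random Hermitian matrix. The real and imaginary parts $\xi$ of its entries on and above the diagonal are independent and centred, with $\mathbb E e^{\xi^2/K^2}\le2$. The off-diagonal entries are either all real with variance $1$, or all complex with real and imaginary parts of variance $1/2$. Thus $\|W\|\approx2\sqrt n$. The entries need not be identically distributed, and the eigenbasis of $A$ is arbitrary.

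Write $\tilde\lambda_j,\tilde u_j$ for the ordered eigenvalues and the eigenvectors of $A+W$. **All constants $C,c>0$ depend only on $K$.** For a simple eigenvalue $\lambda_k$, put
$$\delta_k=\min_{j\ne k}|\lambda_k-\lambda_j|,\qquad S_k=\sum_{j\ne k}\frac1{(\lambda_k-\lambda_j)^2}.$$

**Theorem 1 (exact threshold).** Let $p\ge\log(e+\delta_k)$. With probability at least $1-Ce^{-p}$,
$$\Big|\,|\langle\tilde u_k,u_k\rangle|^2-(1-S_k)_+\Big|\le Cp\,\delta_k^{-2/3}.$$
If $S_k\ge1$, the same bound holds for $\max_i|\langle\tilde u_i,u_k\rangle|^2$. If $1-S_k\ge Cp\,\delta_k^{-2/3}$, the error improves to $C\delta_k^{-1}\sqrt{p/(1-S_k)}$.

So whenever $\delta_k\to\infty$, however slowly, $\tilde u_k$ is consistent if and only if $S_k\to0$, and all correlation is lost exactly at $S_k=1$. For example, if $\lambda_1-\lambda_{j+1}=\sqrt{aj\log n}$, the squared overlap of the top eigenvectors tends to $(1-1/a)_+$. Here the gap is of order $\sqrt{\log n}$, while the noise has norm $2\sqrt n$.

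**Theorem 2 (Rayleigh–Schrödinger theory up to the threshold).** Suppose $S_k<1$ and $\log\frac e{1-S_k}\le p\le c(1-S_k)\delta_k^{2/3}$. Let $\Pi\succeq0$ be deterministic with $\Pi u_k=0$. With probability at least $1-Ce^{-p}$,
$$\Big|\tilde\lambda_k-\lambda_k-\sum_{j\ne k}\frac1{\lambda_k-\lambda_j}\Big|\le C\sqrt{p(1-S_k)},\qquad
\langle\tilde u_k,\Pi\tilde u_k\rangle\le Cp\sum_{j\ne k}\frac{\langle u_j,\Pi u_j\rangle}{(\lambda_k-\lambda_j)^2}.$$
Moreover, for every $A$ and every simple $\lambda_k$, with no further hypothesis,
$$\mathbb E\sin^2\angle(\tilde u_k,u_k)\le CS_k.$$

Taking $\Pi=u_ju_j^*$ gives $|\langle\tilde u_k,u_j\rangle|\le C\sqrt p/|\lambda_k-\lambda_j|$, with no factor of $\log n$.

**Theorem 3 (no spectral assumption).** For every $A$ and every $p\ge\log n$, with probability at least $1-Ce^{-p}$,
$$(\lambda_1-\lambda_j)\,|\langle\tilde u_1,u_j\rangle|\le C\sqrt p\qquad\text{for all }j.$$

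All three follow from one resolvent estimate. For $\omega=x+\mathrm iy$, define
$$M=(A-\omega)^{-1},\quad z(\omega)=\omega+\sum_j\frac1{\omega-\lambda_j},\quad \kappa=1-\sum_j\frac1{|\omega-\lambda_j|^2},\quad N=\kappa y^2.$$
Note that $\Im z=\kappa y$.

**Theorem 4 (dimension-free local law).** There is $C_0=C_0(K)$ with the following property. Let $p\ge1$, $0<y\le e^p$ and $N\ge C_0p$. Let $\Pi\succeq0$ be deterministic and put $G=(A+W-z(\omega))^{-1}$. With probability at least $1-e^{-p}$:

* **(a)** $|\operatorname{tr}(G-M)|\le C_0p/\Im z$.
* **(b)** $|\operatorname{tr}\Pi(G-M)|\le\frac1{10}\sqrt{C_0p/N}\,\operatorname{tr}(\Pi\,\Im M)$.
* **(c)** If also $y^3\sum_j|\omega-\lambda_j|^{-3}\le\frac14$, then $\#\{j:\tilde\lambda_j>\Re z\}=\#\{j:\lambda_j>x\}$.

## 2. Previous work and what is new

References are from memory. None is used in the proofs.

**Perturbation bounds.** Davis and Kahan (1970) need $\delta_k\gg\sqrt n$. Vu (2011), O'Rourke–Vu–Wang (2018, 2023) and Wang (2024) allow smaller gaps when $A$ has low rank. Tran and Vu (2024–25) allow them when few eigenvalues lie near $\lambda_k$. Relative perturbation bounds (Jirak–Wahl) need, for Wigner noise, that $\delta_k^{-1}\sum_{j\ne k}|\lambda_k-\lambda_j|^{-1}$ be small. This quantity can exceed $S_k$ by a power of $n$.

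Zhong (2017) proved the bound of Theorem 3, with $p\asymp\log n$, under a stronger condition still, for noise independent in the eigenbasis of $A$. He asked for the optimal spectral condition, and whether $\sqrt{\log n}$ can be removed for a fixed $j$. Theorems 1–3 answer both questions for Wigner noise.

**Phase transitions.** For spikes at distance of order $\sqrt n$ from the rest of the spectrum, the overlap formula is the Baik–Ben Arous–Péché transition. It is due to Benaych-Georges–Nadakuditi (2011) in finite rank and to Capitaine (2013) for convergent spectra. Lee and Schnelli (2016) obtained it for certain i.i.d. diagonal $A$. The theory of Bandeira–Boedihardjo–van Handel (2023), Brailovskaya–van Handel (2024) and Bandeira–Cipolloni–Schröder–van Handel (2024) allows arbitrary $A$ and much more general noise. In our units it resolves the spectrum only at scales above $n^{1/4}$.

**Local laws.** Estimates of the form (a) and (b) are known, with $n^\varepsilon$ or polylogarithmic losses, for regular deformations or Gaussian noise (Knowles–Yin; Erdős–Krüger–Schröder; von Soosten–Warzel; Benigni). I also recall recent work of Cipolloni, Erdős and Henheik on general deformations. To my knowledge all of these lose factors that grow with $n$, so they do not reach bounded or arbitrarily slowly growing gaps.

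**New here.** Theorems 1 and 2 cover every matrix and every simple eigenvalue, with the correct index and no dependence on $n$. Theorem 3 removes the spectral hypothesis altogether. Theorem 4 is dimension-free and includes an exact eigenvalue count.

**Sharpness and scope.** The exponent $2/3$ in Theorem 1 is optimal. For $A=\sqrt n\,uu^*$ and GUE noise, the squared overlap has order $n^{-1/3}$ (Bao–Wang, 2022). The order $\sqrt{\log n}$ in Theorem 3 is optimal by first-order perturbation theory for Gaussian noise. I do not know whether the restriction $p\ge\log\delta_k$ in Theorem 1 can be dropped. Unlike Zhong, I assume equal off-diagonal variances. His counterexample, whose noise has a zero row, shows that the results cannot extend to all variance profiles.

**Borrowed ideas.** The map $z(\omega)$ is the inverse of Biane's subordination function. Following its characteristics is an idea of Pastur, developed by Huang–Landon and von Soosten–Warzel. Combining characteristics with moment comparison is the "zigzag" method of Cipolloni, Erdős and their coauthors. Exchangeable pairs are due to Stein. The additional devices here are a saturating Lyapunov function, an integration by parts adapted to it (Lemma 8), and an observable that locks the eigenvalue count.

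## 3. Proof of Theorem 4

### 3.1 Set-up

Write $W=\sum_\alpha w_\alpha B_\alpha$ with independent real $w_\alpha$ of variance $v_\alpha$. Each $B_\alpha$ is one of $e_ae_a^*$, $\ e_ae_b^*+e_be_a^*$ or $\ \mathrm i(e_ae_b^*-e_be_a^*)$. For a matrix $T$, let $T_\alpha$ be its principal block on $\{a,b\}$. Direct calculation gives
$$\sum_\alpha v_\alpha B_\alpha TB_\alpha=(\operatorname{tr}T)I+\mathcal E(T).$$
Here $\mathcal E(T)$ is a diagonal matrix with entries $O(|T_{aa}|)$, plus $T^{\mathsf T}$ in the real case. So $\mathcal E$ is bounded by $C$ in both the operator norm and the Frobenius norm $\|\cdot\|_F$.

Put $m=\operatorname{tr}M$. In this section, for $t\in[0,1]$,
$$z_t=\omega-tm,\qquad \kappa_t=1-t(1-\kappa),\qquad \eta=\Im z_t=\kappa_ty\ge N/y,$$
$$G=(A+\sqrt t\,W-z_t)^{-1},\qquad X=\operatorname{tr}G-m.$$
At $t=0$ we have $G=M$. At $t=1$ we have the resolvent in the theorem. We often use $\Im G=\eta G^*G=\eta GG^*$.

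Set
$$\Lambda=\sqrt{pN},\qquad R=e^{Lp},\qquad \beta(t)=\Lambda^2/\eta^2+1/\kappa_t.$$
The constant $L\ge1$ is chosen at the end. We then take $C_0\ge(40L)^2$, so that $4Lp\le\Lambda\le N\le y^2$. The constants $C$ in this section depend on neither $L$ nor $C_0$. Since $1/\kappa\le y^2\le e^{2p}$,
$$\int_0^1\beta\,dt\le p+1+\log(1/\kappa)\le4p.\tag{1}$$

We track finitely many *observables*. Each consists of a function $g$, a deviation $Y$, a scale $\ell$ and a weight $\pi$.

**Type T.** Take $g=Y=\eta X$ and $\ell=\pi=1$.

**Type P.** For a nonzero $\Gamma\succeq0$, take
$$g=\operatorname{tr}\Gamma G,\qquad g_0=\operatorname{tr}\Gamma M,\qquad Y=\Lambda\log\frac{g-\bar g_0}{g_0-\bar g_0},\qquad \ell=\frac\Lambda{\Im g}.$$
The fraction has real part at least $1/2$. Let $d_a=\|Me_a\|$, so that $d_a\le1/y$ and $\sum_a d_a^2\le1$. We use:

* $\Gamma=\Pi$ (if nonzero), with weight $1$;
* $\Gamma=e_ae_a^*$, with weight $d_a^2$;
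* $\Gamma=ff^*$, where $f=e_a/d_a+\zeta e_b/d_b$, $a<b$ and $\zeta^4=1$, with weight $d_a^2d_b^2$.

**Type V.** This is used only under the hypothesis of (c), which we call the *gap case*. Write the eigenvalues of $A+\sqrt tW$ as $\Re z_t+\eta\xi_j$, and put
$$V=\tfrac12\big(\eta\,\Im\operatorname{tr}G-\eta^2\operatorname{tr}G^2\big)=\sum_j\frac{1-\mathrm i\xi_j}{(1+\xi_j^2)^2}.$$
Then $\Re V=\eta^4\|G^2\|_F^2$, and the initial value satisfies $|V_0|\le1/4$. Take $g=V$, $Y=\Lambda(V-V_0)$, $\ell=\Lambda$ and $\pi=1$.

For each observable $i$, let
$$Z_i=\log\pi_i+\sqrt{1+|Y_i|^2}.$$
In the gap case we add one more index $*$. Set $Z_*=0$ if $\#\{j:\xi_j>0\}=\#\{j:\lambda_j>x\}$, and $Z_*=Lp$ otherwise. Define
$$F=\sum_ie^{Z_i},\qquad \Phi=\frac R3\Big(1-(1-F/R)_+^3\Big),$$
$$\mu_i=(1-F/R)_+^2\,e^{Z_i},\qquad \nu_i=\min(1,R/F)\,e^{Z_i}.$$
Then $\mu_i\le\nu_i$ and $\sum_i\nu_i=\min(F,R)\le3\Phi$. At $t=0$ we have $\Phi\le F\le C$.

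Call $w=(w_\alpha)$ **good** at time $t$ if $F<R$. All $\mu_i$ vanish at other points. In the gap case, a good point has the correct count and $|V|\le1/2$. The count can change only where some $\xi_j=0$. There $|V|\ge1$, so $F>R$ on a neighbourhood. Hence $\Phi$ is $C^1$ for $t>0$, and $d\Phi=\sum_{i\ne*}\mu_i\,dZ_i$.

Our goal is the inequality $\frac d{dt}\mathbb E\Phi\le C\beta\,\mathbb E\Phi$. Fix $t>0$, write $\partial_\alpha=\partial/\partial w_\alpha$, and let $\mathbf e_\alpha$ be the corresponding coordinate vector. Put
$$\sigma_{\alpha i}=\max\Big\{\ell_i|\partial_\alpha g_i|,\ \ell_i|\partial^2_\alpha g_i|,\ (\ell_i|\partial^3_\alpha g_i|)^{1/2}\Big\},\qquad \sigma_{\alpha*}=\sigma_{\alpha V}.$$

**A reduction for types T and V.** Let $G'$ be the resolvent at a point $z'$ of the circle $|z'-z_t|=\eta/2$. The identity $G'-G=(z'-z_t)GG'$ gives
$$\|G'f\|\le2\|Gf\|\ \text{ for all }f,\qquad \|G'_\alpha\|\le2\|G_\alpha\|,\qquad |G'_{aa}|\le2|G_{aa}|.\tag2$$
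By Cauchy's formula, any $w$-derivative or increment of $\eta X$ or $V$ is at most $C$ times the circle average of the modulus of the same derivative or increment of $\eta\operatorname{tr}G'$.

### 3.2 Changing one entry

**Lemma 5.** Let $w$ be good and $\tilde w=w+h\mathbf e_\alpha$, with $h\in\mathbb R$ arbitrary. Mark values at $\tilde w$ by tildes. Put $\tau=h^2/N$, and let $\Omega$ denote quantities of the form $C(1+\tau)^C$. Then
$$\|\tilde G_\alpha\|\le\Omega/y,\qquad \Omega^{-1}\Im G\preceq\Im\tilde G\preceq\Omega\,\Im G,\tag3$$
$$\sum_a|\tilde G_{aa}|^2\le\Omega,\qquad \|\tilde G\|_F^2\le\Omega/\kappa_t,\qquad \text{and in the gap case }\ \eta^2\|\tilde G^2\|_F\le\Omega.\tag4$$
Moreover, for every $i$,
$$|\tilde Z_i-Z_i|\le C_1\big(|h|\,\sigma_{\alpha i}(w)+\Lambda\tau\big).\tag5$$

*Proof.* **Bounds at $w$.** Goodness gives $\eta|X|\le\Lambda\le\eta y$. Therefore $\|G\|_F^2=\Im\operatorname{tr}G/\eta\le2/\kappa_t$. In the gap case, $\eta^4\|G^2\|_F^2=\Re V\le1/2$.

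For type P we have
$$|g-g_0|\le2\,\Im g_0\,(e^{|Y|/\Lambda}-1),\qquad e^{|Y|/\Lambda}\le e\,\pi^{-1/\Lambda}.\tag6$$
Since $|M_{aa}|\le d_a$, this gives $|G_{aa}|\le2d_ae^{|Y_a|/\Lambda}$. By Hölder's inequality,
$$\sum_a|G_{aa}|^2\le4\Big(\sum_ad_a^2e^{|Y_a|}\Big)^{2/\Lambda}\le C.$$
Also $|G_{aa}|\le Cd_a^{1-2/\Lambda}\le C/y$, because $y\le e^\Lambda$. For the vectors $f=e_a/d_a+\zeta e_b/d_b$ we have $\Im g_0=y\|Mf\|^2\le4y$. Polarization then gives
$$|(G-M)_{ab}|\le Cy(d_ad_b)^{1-2/\Lambda}\le C/y.$$
Thus every entry of $G$ is at most $C/y$ in modulus.

**Bounds at $\tilde w$.** Write $\theta=\sqrt t\,h$ and $B=B_\alpha$. If $|\theta|\le cy$, then $\tilde G_\alpha=(I+\theta G_\alpha B)^{-1}G_\alpha$ has norm at most $C/y$. Otherwise $\|\tilde G_\alpha\|\le1/\eta\le y/N\le C\tau/y$. This proves the first part of (3).

Let $Q$ be the coordinate projection onto $\{a,b\}$. Then $\|\tilde GQ\|^2\le\|\tilde G_\alpha\|/\eta\le\Omega/N$, and likewise for $G$. The identities
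$$\tilde G=(I-\theta\tilde GB)G,\qquad G=(I+\theta GB)\tilde G$$
now give the second part of (3). They also give $\|\tilde G-G\|_F\le|h|\Omega/N\le\Omega$. These two facts transfer (4) from $w$ to $\tilde w$.

**Proof of (5), type P.** From $\tilde G=G-\theta GBG+\theta^2GB\tilde GBG$,
$$|\tilde g-g|\le|h||\partial_\alpha g|+h^2\|\tilde G_\alpha\|\,\Im g/\eta\le\Im g\,\big(|h|\sigma/\Lambda+\Omega\tau\big).$$
For $\zeta,\tilde\zeta$ in the upper half-plane,
$$|\log\tilde\zeta-\log\zeta|\le C\log\Big(1+\frac{|\tilde\zeta-\zeta|}{\min(|\zeta|,|\tilde\zeta|)}\Big).$$
Apply this to $g-\bar g_0$ and $\tilde g-\bar g_0$. By (3), both have modulus at least $\Im g/\Omega$. Hence
$$|\tilde Y-Y|\le C\Lambda\log\big(1+\Omega(|h|\sigma/\Lambda+\tau)\big)\le C(|h|\sigma+\Lambda\tau).$$
This suffices, since $|\tilde Z-Z|\le|\tilde Y-Y|$.

**Types T and V.** If $\tau\le1$, then along the segment (2) and (3) give
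$$|\partial_\alpha^2(\eta\operatorname{tr}G')|\le4\eta\|G'Q\|^2\|G'_\alpha\|\le C/N.$$
So $|\tilde g-g|\le|h||\partial_\alpha g|+C\tau$. If $\tau>1$, then $|\tilde g-g|\le C\le C\tau$, because $\tilde G'-G'$ has rank at most $2$ and norm at most $4/\eta$. In both cases $|\tilde Y-Y|$ obeys the bound in (5).

**The index $*$.** If $\tilde Z_*\ne Z_*$, some point of the segment has $|V|\ge1$. The increment of $Y_V$ from $w$ to that point is at least $\Lambda/2\ge|\tilde Z_*-Z_*|$. So the bound for type V applies. ∎

### 3.3 A dimension-free sum of squares

For a large constant $C_2$, define
$$s_{\alpha i}(w)=\sup\Big\{\frac{\sigma_{\alpha i}(w+h\mathbf e_\alpha)}{(1+|h|+|h'|)^{C_2}}\ :\ h,h'\in\mathbb R,\ \ w+h'\mathbf e_\alpha\text{ good}\Big\},$$
with $\sup\emptyset=0$.

**Lemma 6.** For every $w$ and every $i$, we have $\sum_\alpha s_{\alpha i}(w)^2\le Ct\beta(t)$.

*Proof.* Fix $\alpha,h,h'$ as in the supremum. Let $P$ denote quantities of the form $C(1+|h|+|h'|)^C$. By Lemma 5, the bounds (3) and (4) hold with $P$ in place of $\Omega$ at both $w$ and $w+h\mathbf e_\alpha$. In particular the values of $\ell_i$ at these two points differ by a factor of at most $P$.

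Consider $g=\operatorname{tr}\Gamma G$. At $w$, put $T=G\Gamma G$ and
$$k_\alpha=|T_{ab}|+|T_{ba}|+|T_{aa}G_{bb}|+|T_{bb}G_{aa}|,\qquad o_\alpha=|G_{ab}|+|G_{ba}|+|G_{aa}G_{bb}|.$$
Adding $\theta B$ to the matrix, where $B=B_\alpha$, changes $g$ by $-\theta\operatorname{tr}\big(T_\alpha B(I+\theta G_\alpha B)^{-1}\big)$. For $a\ne b$ this equals
$$-\frac{\theta\operatorname{tr}(T_\alpha B)-\theta^2\operatorname{tr}(T_\alpha\operatorname{adj}G_\alpha)}{D(\theta)},\qquad D(\theta)=1+\theta\operatorname{tr}(G_\alpha B)-\theta^2\det G_\alpha.$$
For $a=b$ it equals $-\theta T_{aa}/D(\theta)$, with $D(\theta)=1+\theta G_{aa}$.

Evaluate at $\theta=\sqrt t\,h$, and let $\tilde G$ be the shifted resolvent. Then:

* the numerator and its derivatives are bounded by $Pk_\alpha$;
* $|D'|+|D''|\le Po_\alpha$, and $o_\alpha\le P$;
* $|1/D|=|\det(I-\theta\tilde G_\alpha B)|\le P$.

So the first two $\theta$-derivatives of $g$ are bounded by $Pk_\alpha$. The numerator has degree at most two, so in the third derivative at least one derivative falls on $D$. The third derivative is therefore bounded by $Pk_\alpha o_\alpha$. Since $\partial_\alpha=\sqrt t\,\partial_\theta$,
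$$\sigma_{\alpha i}(w+h\mathbf e_\alpha)^2\le tP\varrho_\alpha,\qquad\text{where }\ \varrho_\alpha=\ell^2k_\alpha^2+o_\alpha^2\ \text{ is evaluated at }w.\tag7$$
By (4), summing over all coordinates $\alpha'$,
$$\sum_{\alpha'}\varrho_{\alpha'}\le P\big(\ell^2\|T\|_F^2+1/\kappa_t\big).$$
For type P we have $\|T\|_F\le\Im g/\eta$, so this sum is at most $P\beta$.

For types T and V, run the same calculation with $G'$ and $\Gamma=\eta I$, using (2), and average $\varrho_\alpha$ over the circle. Now $\ell\|T\|_F\le4\ell\eta\|G^2\|_F$. This is at most $P\kappa_t^{-1/2}$ for type T and at most $P\Lambda/\eta$ for type V. So (7) holds, and again the sum is at most $P\beta$.

In every case,
$$\sigma_{\alpha i}(w+h\mathbf e_\alpha)^2\le Pt\beta\,\frac{\varrho_\alpha}{\sum_{\alpha'}\varrho_{\alpha'}}.$$
Choose $C_2$ to absorb $P$, take the supremum, and sum over $\alpha$. ∎

### 3.4 The drift

For $i\ne*$ we have $dZ_i=\Re(c_i\,dg_i)$, where
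$$c_i=\frac{\bar Y_i}{\sqrt{1+|Y_i|^2}}\,\frac{dY_i}{dg_i},\qquad |c_i|\le\ell_i,\qquad |\partial_\alpha c_i|\le2\ell_i^2|\partial_\alpha g_i|.$$
Put $\phi_{\alpha i}=\Re(c_i\partial_\alpha g_i)$ and $\psi_{\alpha i}=\Re(c_i\partial^2_\alpha g_i)$, with both equal to zero for $i=*$. Then
$$|\phi|,|\psi|\le\sigma,\qquad |\partial_\alpha\phi-\psi|\le2\sigma^2,\qquad |\partial_\alpha\psi|\le3\sigma^2.\tag8$$
Let $\mathcal D=\partial_t+\frac1{2t}\sum_\alpha v_\alpha\partial_\alpha^2$, where $\partial_t$ acts only through $z_t$. The chain rule gives
$$\frac{d\Phi}{dt}=\sum_{i\ne*}\mu_i\Re(c_i\mathcal Dg_i)+\frac1{2t}\sum_{\alpha,i}\mu_i\big(w_\alpha\phi_{\alpha i}-v_\alpha\psi_{\alpha i}\big).\tag9$$

**Lemma 7.** At good points, $\Re(c_i\mathcal Dg_i)\le C\beta$.

*Proof.* We have $\mathcal DG=XG^2+G\mathcal E(G)G$ and $\eta|X|\le\Lambda$.

*Type P.* Here $|\mathcal Dg|\le(|X|+C/\eta)\,\Im g/\eta$, so $\ell|\mathcal Dg|\le C\Lambda^2/\eta^2$.

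*Type T.* Here
$$\mathcal Dg=\big(\operatorname{tr}G^2-\Im m/\eta\big)g+\eta\operatorname{tr}\big(G^2\mathcal E(G)\big).$$
We have $0\le cg\le|g|$ and $\Re\operatorname{tr}G^2\le\|G\|_F^2=(\Im m+\Im X)/\eta$. Hence
$$\Re(c\,\mathcal Dg)\le|g||X|/\eta+C\|G\|_F^2\le C\beta.$$

*Type V.* Split the velocity of $z_t$ as $-m=-\operatorname{tr}G+X$. There are three contributions to $\mathcal DV$.

First, take the velocity $-\operatorname{tr}G$ together with the second-order terms not involving $\mathcal E$. Write $U_1=\|G\|_F^2$ and $U_2=\operatorname{tr}G^2$. The resulting drifts of $\operatorname{tr}G$, $U_2$ and $\eta$ are $0$, $U_2^2$ and $-\eta U_1$ respectively. So the contribution is
$$-\tfrac12\eta^2(U_1-U_2)^2=-2V^2/\eta^2.$$

Second, the velocity $X$ contributes $-\eta^{-1}\sum_jf'(\xi_j)(\Re X+\xi_j\Im X)$, where $f(\xi)=(1-\mathrm i\xi)(1+\xi^2)^{-2}$. Both $|f'|$ and $|\xi f'+3f|$ are at most $5\,\Re f$. So this contribution is at most $C|X||V|/\eta$ in modulus.

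Third, $\mathcal E$ contributes $\operatorname{tr}(G^2\mathcal E(G))$ to $\mathcal D\operatorname{tr}G$, and the $z$-derivative of this to $\mathcal D\operatorname{tr}G^2$. Its contribution to $\mathcal DV$ is therefore at most $C\eta\|G^2\|_F\|G\|_F\le C/(\eta\sqrt{\kappa_t})$.

Since $|V|\le1/2$, multiplying the three bounds by $\ell=\Lambda$ gives at most $C\beta$. ∎

### 3.5 Integration by parts

The $s_{\alpha i}$ need not be small, so we cannot Taylor-expand $\Phi$. We use an exchangeable pair instead. Put $\varepsilon=1/(24K^2)$, and take $C_0$ large enough that $C_1\Lambda/N\le\varepsilon$.

**Lemma 8.** For each $\alpha$,
$$\Big|\mathbb E\sum_i\mu_i(w_\alpha\phi_{\alpha i}-v_\alpha\psi_{\alpha i})\Big|\le C\,\mathbb EJ,\qquad J=\sum_i\nu_is_{\alpha i}^2.$$

*Proof.* Drop $\alpha$ from $\phi,\psi,\sigma,s$. Obtain $\tilde w$ from $w$ by independently resampling coordinate $\alpha$. Put
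$$q_i=\phi_i+\tilde w_\alpha\psi_i,\qquad \tilde q_i=\tilde\phi_i+w_\alpha\tilde\psi_i,\qquad I_i=(w_\alpha-\tilde w_\alpha)(\mu_iq_i-\tilde\mu_i\tilde q_i).$$
Averaging $(w_\alpha-\tilde w_\alpha)q_i$ over $\tilde w_\alpha$ gives $w_\alpha\phi_i-v_\alpha\psi_i$. So the expectation to be bounded equals $\frac12\mathbb E\sum_iI_i$.

Each $I_i$ is symmetric in $w$ and $\tilde w$, so it is enough to consider $|w_\alpha|\le|\tilde w_\alpha|$. Put $r=1+2|\tilde w_\alpha|$. We claim that
$$\sum_i|I_i|\le Ce^{3\varepsilon r^2}J+C(1+|w_\alpha|)\tilde J.\tag{10}$$
This proves the lemma, because $J$ is independent of $r$, $\tilde J$ is independent of $w_\alpha$, and $\mathbb Ee^{3\varepsilon r^2}\le C$.

If neither point is good, all $I_i$ vanish. So assume one is good, and let $P$ denote quantities of the form $Cr^C$. By the definition of $s$:

* $s_i$ and $\tilde s_i$ differ by a factor of at most $P$;
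* $\sigma_i\le Ps_i$ along the segment;
* $\sigma_i\le s_i$ at any good point.

We have $q_i-\tilde q_i=\big[\phi_i-\tilde\phi_i-(w_\alpha-\tilde w_\alpha)\psi_i\big]+w_\alpha(\psi_i-\tilde\psi_i)$. Hence (8) gives
$$|q_i|+|\tilde q_i|+|Z_i-\tilde Z_i|\le Ps_i,\qquad |q_i-\tilde q_i|\le Ps_i^2.\tag{11}$$
For $i=*$, bound $|Z_*-\tilde Z_*|$ by an increment of $Y_V$, as in Lemma 5.

Call $i$ *steep* if $\tilde w$ is good and $C_1\tilde s_i\ge\varepsilon r$. For such $i$ we have $r\le C\tilde s_i$ and $1\le Ps_i$. Therefore
$$|I_i|\le P\mu_is_i+r(1+|w_\alpha|)\tilde\mu_i\tilde s_i\le P\nu_is_i^2+C(1+|w_\alpha|)\tilde\nu_i\tilde s_i^2.$$
These terms satisfy (10).

For the remaining $i$, (11) gives
$$|I_i|\le P\mu_is_i^2+Ps_i|\mu_i-\tilde\mu_i|.\tag{12}$$
Let $\mathbf f=(e^{Z_i/2})_i$. Then $(\sqrt{\mu_i})_i=\Psi(\mathbf f)$, where $\Psi(\mathbf f)=(1-|\mathbf f|^2/R)_+\mathbf f$ is $2$-Lipschitz and has norm at most $\sqrt R$. With $F_+=\max(F,\tilde F)$,
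$$|\Psi(\mathbf f)-\Psi(\tilde{\mathbf f})|^2\le16\min(1,R/F_+)\,|\mathbf f-\tilde{\mathbf f}|^2.$$
For $F_+\le4R$ this follows from the Lipschitz bound. For $F_+>4R$, one value of $\Psi$ vanishes and $|\mathbf f-\tilde{\mathbf f}|^2\ge F_+/4$. It follows that
$$\sum_i\big(\sqrt{\mu_i}-\sqrt{\tilde\mu_i}\big)^2\le4\sum_i(\nu_i+\tilde\nu_i)(Z_i-\tilde Z_i)^2\le P_1(J+\tilde J)$$
for some $P_1=Cr^C$. In (12), use
$$Ps_i|\mu_i-\tilde\mu_i|\le P_1^{-1}\big(\sqrt{\mu_i}-\sqrt{\tilde\mu_i}\big)^2+P_1P^2s_i^2(\mu_i+\tilde\mu_i).$$
The non-steep terms therefore total at most
$$PJ+\tilde J+P\Sigma,\qquad \Sigma=\sum_{i\text{ not steep}}\tilde\mu_is_i^2.$$

It remains to bound $\Sigma$, which vanishes unless $\tilde w$ is good. In that case each non-steep $i$ has $s_i\le P$. By (5), applied at $\tilde w$, it also has $|Z_i-\tilde Z_i|\le2\varepsilon r^2$.

If $F\le2R$, then $\tilde\mu_i\le2e^{2\varepsilon r^2}\nu_i$ for these $i$, so $\Sigma\le2e^{2\varepsilon r^2}J$.

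If $F>2R$, use $\Sigma\le PR$. Now $(\nu_i/R)_i$ is a probability vector, and Jensen's inequality gives
$$\sum_i\frac{\nu_i}R(Z_i-\tilde Z_i)\ge\log(F/\tilde F)\ge\log2.$$
By Cauchy–Schwarz and (11), $R\le PJ$. So $\Sigma\le PJ$.

Since $P\le Ce^{\varepsilon r^2}$, (10) follows. ∎

### 3.6 Conclusion

For fixed $A,\omega,\Pi$ and $p$, the derivative $|d\Phi/dt|$ is at most a constant times $1+\|W\|/\sqrt t$. So we may integrate (9) and take expectations. Lemmas 6–8 give
$$\frac d{dt}\mathbb E\Phi\le C\beta\,\mathbb E\sum_i\nu_i\le C\beta\,\mathbb E\Phi.$$
By (1), $\mathbb E\Phi\le e^{C_3p}$ at $t=1$, with $C_3$ independent of $L$. Choose $L=C_3+3$. Since $\Phi=R/3$ off the good set, $w$ is good with probability at least $1-e^{-p}$.

Goodness gives (a) and (c) directly. By (6) it also gives $|g-g_0|\le4L\sqrt{p/N}\,\Im g_0$ for $\Gamma=\Pi$, which implies (b). ∎

## 4. Proofs of Theorems 1–3

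We may assume $C_0\ge10^3$. In Theorems 1–3 we may also assume that $p$ exceeds a large constant, since otherwise the probability bounds are vacuous. From now on $G(z)=(A+W-z)^{-1}$. The spectral theorem gives
$$\langle\tilde u_i,\Pi\tilde u_i\rangle\le\frac{|\tilde\lambda_i-z|^2}{\Im z}\operatorname{tr}\big(\Pi\,\Im G(z)\big).\tag{13}$$

**Lemma 9.** Fix $p\ge1$, $1\le\rho\le e^p$, $x_0\in\mathbb R$ and $\Pi\succeq0$. With probability at least $1-C\rho^4e^{-p}$, the bound
$$\langle\tilde u_i,\Pi\tilde u_i\rangle\le CN(\omega)\sum_j\frac{\langle u_j,\Pi u_j\rangle}{|\omega-\lambda_j|^2}$$
holds for all $i$ and all $\omega$ in the upper half-plane such that $|\omega-x_0|\le\rho$, $N(\omega)\ge C_0p$ and $|\tilde\lambda_i-\Re z(\omega)|\le\Im z(\omega)$.

*Proof.* Consider the set of $\omega$ satisfying the first two conditions. On it, $y\ge\Im z\ge1/\rho$. By Cauchy–Schwarz, $|z(\omega)-z(\omega')|\le2|\omega-\omega'|$. Apply Theorem 4(b) on a $1/(4\rho)$-net of this set, with at most $C\rho^4$ points. Moving to the nearest net point changes the Poisson kernels in $\Im G$ and $\Im M$ by bounded factors. So $\operatorname{tr}(\Pi\Im G)\le C\operatorname{tr}(\Pi\Im M)$ on the whole set. Now use (13). ∎

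### Proof of Theorem 3

Let $N_0=15C_0p$. For each $x$, the function $\kappa(x+\mathrm iy)-N_0/y^2$ increases strictly in $y$ from $-\infty$ to $1$. So $N(\omega)=N_0$ defines a continuous curve $\omega_x=x+\mathrm iy(x)$. On this curve $y^2\le N_0+n$ and $|z-\omega|\le\sqrt n$.

Apply Theorem 4(b) at $x=\lambda_1$ with $\Pi=u_1u_1^*$. It shows that $g=\langle u_1,Gu_1\rangle$ satisfies $|g-\mathrm i/y|\le1/(10y)$. Hence
$$0<\Re g+\Im g=\sum_i|\langle\tilde u_i,u_1\rangle|^2\,\frac{\tilde\lambda_i-\Re z+\Im z}{|\tilde\lambda_i-z|^2},$$
which forces $\tilde\lambda_1\ge\Re z-\Im z$. Since $\Re z(\omega_x)\to\infty$ as $x\to\infty$, some $x\ge\lambda_1$ satisfies $|\tilde\lambda_1-\Re z(\omega_x)|\le\Im z(\omega_x)$.

By Markov's inequality, $\|W\|_F\le e^{2p}$ with probability at least $1-Ce^{-p}$. On that event $|\omega_x-\lambda_1|\le\sqrt n+2y+\|W\|\le e^{3p}$. Apply Lemma 9 with parameter $15p$, $\rho=e^{3p}$ and $x_0=\lambda_1$ to each $\Pi=u_ju_j^*$. With probability at least $1-Ce^{-p}$,
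$$|\langle\tilde u_1,u_j\rangle|^2\le Cp/|\omega_x-\lambda_j|^2\qquad\text{for all }j.$$
Finally, $|\omega_x-\lambda_j|\ge\lambda_1-\lambda_j$ because $x\ge\lambda_1$. ∎

### Proof of Theorem 2

Shift $A$ so that $\lambda_k=0$. Write $\delta=\delta_k$, $S=S_k$, $\gamma=1-S$ and $E_*=-\sum_{j\ne k}\lambda_j^{-1}$. The hypotheses say that $\gamma\ge e^{1-p}$ and $\gamma\ge C_*p\,\delta^{-2/3}$, where $C_*=1/c$ is as large as we wish. Put
$$y_0=(2C_0p/\gamma)^{1/2},\qquad d=10^{-4}\gamma\delta.$$
Then $y_0\le e^p$ and $y_0^3\le10^{-5}\delta$. In particular $y_0\le d/10$.

We have the identity
$$z(\omega)=E_*+\gamma\omega+\frac1\omega+\omega^2\sum_{j\ne k}\frac1{\lambda_j^2(\omega-\lambda_j)}.$$
For $|\omega|\le4d$ we also have $|\kappa(\omega)-\gamma|\le|\omega|^{-2}+3|\omega|/\delta$. So on the annulus $y_0\le|\omega|\le4d$,
$$|z(\omega)-E_*-\gamma\omega|\le\gamma|\omega|/100,\qquad |\kappa(\omega)-\gamma|\le\gamma/100.\tag{14}$$
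In particular $N(\omega)\ge C_0p$ there whenever $y\ge y_0$.

Consider the four points $\omega=\pm2y_0+\mathrm iy_0$ and $\omega=\pm3d+\mathrm iy_0$. At each of them,
$$y_0^3\sum_j|\omega-\lambda_j|^{-3}\le5^{-3/2}+8y_0^3/\delta\le1/4.$$
By Theorem 4(c), exactly $k-1$ eigenvalues exceed $\Re z(\omega)$ for the two points on the right, and exactly $k$ for the two on the left. With (14) this gives, with probability at least $1-4e^{-p}$,
$$|\tilde\lambda_k-E_*|\le3\gamma y_0,\qquad |\tilde\lambda_i-E_*|\ge2\gamma d\quad(i\ne k).\tag{15}$$
The first inequality is the claimed eigenvalue bound.

At $\omega=2y_0+\mathrm iy_0$ we have $|\tilde\lambda_k-z|\le C\,\Im z$ and $N\le Cp$. Also $|\omega-\lambda_j|\ge|\lambda_j|/2$ for $j\ne k$. So (13) and Theorem 4(b) give the eigenvector bound.

The expectation bound is trivial unless $S$ is below a small constant. In that case $\gamma\ge1/2$ and $\delta\ge S^{-1/2}$ is large. Take $\Pi=I-u_ku_k^*$ and integrate the tail bound over $2\le p\le c\delta^{2/3}/2$. This gives
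$$\mathbb E\sin^2\angle(\tilde u_k,u_k)\le CS+Ce^{-c\delta^{2/3}/2}\le CS,$$
because $S\ge\delta^{-2}$. ∎

### Proof of Theorem 1

Keep the notation above, with $\lambda_k=0$.

**Case 1: $\gamma\ge2C_*p\,\delta^{-2/3}$.** The preceding proof applies with $2p$ in place of $p$, and gives (14) and (15). Put
$$b_i=|\langle\tilde u_i,u_k\rangle|^2,\qquad g(z)=\sum_i\frac{b_i}{\tilde\lambda_i-z},\qquad \Delta(\omega)=g(z(\omega))+\frac1\omega.$$
Let $\mathcal C$ be the circle $|\omega|=d$. Choose at most $Cd/y_0\le Ce^p$ points of $\mathcal C$ with $y\ge y_0$, including $\mathrm id$, so that every point of the upper semicircle is within arc length $Cy_0$ of one of them. Apply Theorem 4(b) with parameter $2p$ and $\Pi=u_ku_k^*$. With probability at least $1-Ce^{-p}$, it gives $|\Delta|\le y_0/d^2$ at all these points.

At $\omega=\mathrm id$ this implies
$$\sum_i\frac{b_i}{|\tilde\lambda_i-z|^2}=\frac{\Im g}{\Im z}\le\frac C{\gamma d^2}.$$
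By (14) and (15), each distance $|\tilde\lambda_i-z(\omega)|$ varies by a bounded factor along $\mathcal C$. So $|g'(z(\omega))|\le C/(\gamma d^2)$ on all of $\mathcal C$. Cauchy's estimate and (14) give $|z'|\le2\gamma$ there. Hence $|\Delta'|\le C/d^2$. Using conjugation symmetry, $|\Delta|\le Cy_0/d^2$ on all of $\mathcal C$.

By (14) and (15), the curve $z(\mathcal C)$ winds once around $\tilde\lambda_k$ and around no other eigenvalue. The constant Laurent coefficient of $z'$ at $0$ is $\gamma$. Therefore
$$b_k=-\frac1{2\pi\mathrm i}\oint_{\mathcal C}g(z(\omega))\,z'(\omega)\,d\omega=\gamma-\frac1{2\pi\mathrm i}\oint_{\mathcal C}\Delta(\omega)\,z'(\omega)\,d\omega.$$
It follows that
$$|b_k-\gamma|\le C\gamma y_0/d\le C\delta^{-1}\sqrt{p/\gamma}\le C\delta^{-2/3}.$$

**Case 2: $\gamma<2C_*p\,\delta^{-2/3}$.** This case includes $S\ge1$. Put $\epsilon=4C_*p\,\delta^{-2/3}$. It suffices to prove that $\max_ib_i\le C\epsilon$, and we may assume $\epsilon<1$.

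For each $x$, the function $\kappa(x+\mathrm iy)-\epsilon(1+x^2/y^2)$ increases strictly in $y$ from $-\infty$ to $1-\epsilon$. So $N(\omega)=\epsilon|\omega|^2$ defines a continuous curve over the real axis. Along it $|z-\omega|\le\sqrt n$, so $\Re z$ takes every real value.

On this curve,
$$\epsilon\le\kappa\le1-S(1+|\omega|/\delta)^{-2}\le(1-S)_++2|\omega|/\delta.$$
Hence $|\omega|\ge\epsilon\delta/4$. Split the curve into the pieces
$$2^l\epsilon\delta/4\le|\omega|\le2^{l+1}\epsilon\delta/4,\qquad l=0,1,\dots$$
On the $l$-th piece, $|\omega|\le e^{p+l}$ and $N\ge4^l\epsilon^3\delta^2/16\ge5C_0(p+l)$.

Apply Lemma 9 to each piece, with parameter $5(p+l)$, $\rho=e^{p+l}$, $x_0=0$ and $\Pi=u_ku_k^*$. The failure probabilities sum to at most $Ce^{-p}$. Every $\tilde\lambda_i$ equals $\Re z(\omega)$ for some $\omega$ on the curve. Outside the failure events, therefore,
$$b_i\le CN(\omega)/|\omega|^2=C\epsilon\qquad\text{for every }i.\qquad∎$$
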